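\documentclass[12pt]{article}

\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}

\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
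\newtheorem{result}[theorem]{Result}

\title{MRD-codes arising from scattered polynomials over $\F_{q^n}$, $n$ odd: the classification for every $q\geq 17$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The trinomial $x^q+x^{q^3}+cx^{q^5}$ of \cite{CMZ,MMZ} is one of several polynomials that define MRD-codes of $\F_q^{n\times n}$, with minimum distance $n-1$ and left idealiser isomorphic to $\F_{q^n}$, outside the family of generalized twisted Gabidulin codes. All of them require $n$ to be even. We prove that no such code exists when $n\geq 7$ is odd and $q\geq 17$. It follows that, for every odd $n\geq3$ and every $q\geq 17$, each maximum scattered $\F_q$-linear set of $\PG(1,q^n)$ is of pseudoregulus or of Lunardon--Polverino type. The bound on $q$ does not depend on $n$, and the degree of the polynomial is arbitrary. This uniformity comes from replacing the Lang--Weil estimate by the Hodge index theorem on a suitable surface.
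\end{abstract}

\section{Introduction and preliminary results}

Let $q$ be a power of a prime $p$ and let $\cL_{n,q}$ be the algebra of \emph{$q$-polynomials} $f(x)=\sum_{i=0}^{n-1}a_ix^{q^i}$ over $\F_{q^n}$, composed modulo $x^{q^n}-x$. These are exactly the $\F_q$-linear maps of $\F_{q^n}$, so $\cL_{n,q}\cong\F_q^{n\times n}$. An \emph{$\F_q$-linear rank-distance code} is an $\F_q$-subspace $\cC$ of $\cL_{n,q}$, and its \emph{minimum distance} $d$ is the least rank of a nonzero element. Delsarte \cite{Del} showed that $\dim_{\F_q}\cC\leq n(n-d+1)$, and $\cC$ is an \emph{MRD-code} if equality holds. Two codes are \emph{equivalent} if one is obtained from the other by applying a field automorphism and composing on both sides with invertible $q$-polynomials. The \emph{left idealiser} of $\cC$ is $\{g\in\cL_{n,q}\colon g\circ\cC\subseteq\cC\}$.

We consider MRD-codes with minimum distance $n-1$ and left idealiser isomorphic to $\F_{q^n}$. Up to equivalence they have the form $\la x,f(x)\ra_{\F_{q^n}}$, and the polynomials $f$ which occur are called \emph{scattered}. The known examples fall into two groups.
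\begin{enumerate}
\item Examples with no restriction on the parity of $n$. Here $\gcd(s,n)=1$.
\begin{itemize}
\item The monomials $x^{q^s}$, which give generalized Gabidulin codes \cite{Del,BL}.
\item The binomials $\delta x^{q^s}+x^{q^{n-s}}$ with $\N_{q^n/q}(\delta)\notin\{0,1\}$, which give generalized twisted Gabidulin codes \cite{LP,Sh,LTZ}.
\end{itemize}
\item Examples with $n$ even.
\begin{itemize}
\item The binomials of \cite{CMPZ} for $n=6,8$, and the trinomials of Csajb\'ok, Marino and Zullo \cite{CMZ} and of Marino, Montanucci and Zullo \cite{MMZ} for $n=6$.
\item The quadrinomials of \cite{BZZ,LZ} and their generalizations; see \cite{GGLT} for a recent account.
\end{itemize}
\end{enumerate}
It is natural to ask whether the first group is all there is when $n$ is odd. The associated linear sets have been classified for $q=2$ \cite{Pay}, for $n=3$ \cite{LV} and for $n=4$ \cite{CZ}. The case $n=5$ was recently completed by Longobardi and Pepe \cite{LPe}, after the work of Lia, Longobardi and Zanella \cite{LLZ}. For general $n$ the usual method is to attach a variety to $f$ and to find a rational point on it by the Hasse--Weil or Lang--Weil bound, as in \cite{BZ}. This requires either that the degree of $f$ be small compared with $q^n$, or that $q$ be large compared with $n$. It says nothing about an arbitrary polynomial when $q$ is fixed and $n$ grows. Our main result includes this range.

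\begin{theorem}\label{main}
Let $n\geq 7$ be odd and let $q\geq 17$. Every $\F_q$-linear MRD-code of $\cL_{n,q}$ with minimum distance $n-1$ and left idealiser isomorphic to $\F_{q^n}$ is equivalent to
\[\la x,x^{q^s}\ra_{\F_{q^n}}\qquad\mbox{or to}\qquad\la x,\delta x^{q^s}+x^{q^{n-s}}\ra_{\F_{q^n}},\]
where $\gcd(s,n)=1$ and $\N_{q^n/q}(\delta)\notin\{0,1\}$.
\end{theorem}

By Delsarte duality, Theorem \ref{main} also classifies the MRD-codes with minimum distance $3$ and left idealiser isomorphic to $\F_{q^n}$, for the same $n$ and $q$.

To a scattered polynomial we attach a variety $X\subseteq(\PP^1)^n$ of dimension $n-4$ with no rational points. The arithmetic part of the proof shows that the Frobenius map fixes no component of $X$. A fixed component would give a fibred surface with two disjoint sections, one being the Frobenius image of the other. All the intersection numbers involved scale in the same way with $n$, so the Hodge index theorem bounds $q$ by an absolute constant. The geometric part attaches a matroid of rank four to each component, and shows that only the two classical families allow the Frobenius map to move every component.

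Three ideas are adapted from other settings. The use of the Hodge index theorem is modelled on the proofs of the Hasse--Weil bound by Manin \cite{Man} and by Mattuck and Tate \cite{MT}. The passage from a point count modulo $p$ to a Frobenius splitting appears in Knutson \cite{Knu}. Intersecting a minimal set with its translates is the isoperimetric method of Hamidoune \cite{Ham}.

\section{MRD-codes and maximum scattered $\F_q$-subspaces}

An $n$-dimensional $\F_q$-subspace $U$ of $\F_{q^n}^2$ is \emph{maximum scattered} if it meets each one-dimensional $\F_{q^n}$-subspace in $\F_q$-dimension at most one. Put $U_f=\{(x,f(x))\colon x\in\F_{q^n}\}$. The link with codes is due to Sheekey \cite{Sh}; see also \cite[Section 2]{MMZ}.

\begin{result}\label{res:Sh}
Up to equivalence, the $\F_q$-linear MRD-codes of $\cL_{n,q}$ with minimum distance $n-1$ and left idealiser isomorphic to $\F_{q^n}$ are the codes $\la x,f(x)\ra_{\F_{q^n}}$ with $U_f$ maximum scattered. Two of them are equivalent exactly when their subspaces are $\Gamma\mathrm{L}(2,q^n)$-equivalent.
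\end{result}

For $\gcd(s,n)=1$ write $U^{1,n}_s$ and $U^{2,n}_{s,\delta}$ for the subspaces defined by $x^{q^s}$ and by $\delta x^{q^s}+x^{q^{n-s}}$, $\delta\neq0$. The latter is scattered if and only if $\N_{q^n/q}(\delta)\neq1$ \cite{Zan}. Thus we have to prove the following.

\begin{theorem}\label{thm:sub}
Let $n\geq7$ be odd and let $q\geq17$. Every maximum scattered $\F_q$-subspace $U$ of $\F_{q^n}^2$ is $\GL(2,q^n)$-equivalent to some $U^{1,n}_s$ or to some $U^{2,n}_{s,\delta}$.
\end{theorem}

Until the end of Section \ref{sec:proof}, $n$, $q$ and $U$ are as in this statement.

Let $\K$ be the algebraic closure of $\F_q$ and let $E=\bigoplus_{i\in\Z_n}E_i$ with $E_i=\K^2$. For $J\subseteq\Z_n$ let $\pi_J$ be the projection onto $E_J=\bigoplus_{j\in J}E_j$, and let $J^c=\Z_n\setminus J$. Define $\varphi\colon E\to E$ by $(\varphi x)_{i+1}=x_i^q$, powers being taken entrywise. Its fixed vectors are the vectors $(u,u^q,\dots,u^{q^{n-1}})$ with $u\in\F_{q^n}^2$. Those with $u\in U$ span a $\K$-subspace $V$ of dimension $n$. Recall that a subspace stable under $\varphi^r$ is spanned by vectors fixed by $\varphi^r$. The orthogonal complement $V^\perp$ with respect to $\sum_i\det(x_i,y_i)$ arises in the same way from a subspace $U^\perp$. If $U=U_f$, then $U^\perp=U_{\hat f}$, where $\hat f$ is the adjoint of $f$.

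A point $m=(m_i)$ of $(\PP^1)^n=\prod_i\PP(E_i)$ is a choice of one-dimensional subspaces $m_i\subset E_i$. Put
\[K(m)=V\cap\bigoplus_i m_i,\qquad K'(m)=V^\perp\cap\bigoplus_i m_i .\]
Since $K'(m)=(V+\bigoplus m_i)^\perp$, these spaces have the same dimension. The points fixed by $\varphi$ are those with $m_i=\la u^{q^i}\ra$ for some nonzero $u\in\F_{q^n}^2$, and for them $\dim K(m)=\dim_{\F_q}(U\cap\la u\ra_{\F_{q^n}})$. So $U$ being scattered means that
\begin{equation}\label{eq:scat}
\dim K(m)\leq1\quad\mbox{whenever }\varphi m=m .
\end{equation}
In particular $U^\perp$ is scattered too, and we may interchange $V$ and $V^\perp$. Define
\[\rho(J)=\dim\pi_J(V)-|J|=|J|-\dim(V^\perp\cap E_J),\]
and let $\rho'$ be the same function for $V^\perp$, so that $\rho'(J)=\rho(J^c)$. Both functions are invariant under translations and \emph{submodular}: $\rho(A\cap B)+\rho(A\cup B)\leq\rho(A)+\rho(B)$.

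If $w\in E$ has entries in $\F_{q^n}$ and $w_j\neq0$, put $\overline w_j=\la w_j^{q^{-j}}\ra\in\PG(1,q^n)$. Note that $\overline{(\varphi w)}_{j+1}=\overline w_j$, and that $V\cap E_J$ is always spanned by vectors with entries in $\F_{q^n}$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}[(i)]
\item If $J$ lies in a coset of a proper subgroup of $\Z_n$, then $\rho(J)=\rho'(J)=|J|$.
\item Let $w\in V$ be nonzero, with entries in $\F_{q^n}$ and support $J\neq\Z_n$. Then $U$ contains $\sum_{j\in J}(\lambda w_j)^{q^{-j}}$ for all $\lambda\in\F_{q^n}$, and the points $\overline w_j$, $j\in J$, are not all equal.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $H$ be the subgroup of index $r>1$. If $V\cap E_H\neq0$, it contains a vector $w\neq0$ fixed by $\varphi^r$. For $\lambda\in\F_{q^r}$ the vector $\sum_{i<r}\varphi^i(\lambda w)\in V$ is fixed by $\varphi$, so $U$ contains $\F_{q^r}w_0$, a contradiction. The same holds for $V^\perp$.

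(ii) The given vector is the $0$-th component of $\sum_{i<n}\varphi^i(\lambda w)$. If all the $\overline w_j$ equal $\la u\ra$, it is $g(\lambda)u$ for a $q$-polynomial $g$ with exactly $|J|$ terms. As $U$ is scattered, $g$ has rank one. Then $g(\lambda)=a\Tr_{q^n/q}(b\lambda)$ has $n$ terms, a contradiction.
\end{proof}

\begin{proposition}\label{prop:mono}
Either $U$ is $\GL(2,q^n)$-equivalent to some $U^{1,n}_s$, or
\begin{equation}\label{eq:conn}
\rho(J)\geq2\ \mbox{ and }\ \rho'(J)\geq 2\quad\mbox{whenever }2\leq|J|\leq n-2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $J$ be a smallest set on which $\rho$ or $\rho'$ attains their common minimum over the nonempty proper subsets. Then $|J|<n/2$, and by submodularity every translate of $J$ meeting $J$ equals $J$. So $J$ is a coset, and the minimum is at least $1$ by Lemma \ref{lem:basic}(i).

Suppose that \eqref{eq:conn} fails and now let $J$ be a smallest set violating it, say with $\rho(J)=1$. Again $|J|<n/2$. By submodularity, a translate sharing two points with $J$ equals $J$. If $J$ had a nonzero period, this would apply to every translate meeting $J$, and $J$ would be a coset, against Lemma \ref{lem:basic}(i). Hence $|J\cap(J+a)|\leq1$ for $a\neq0$, and $n\geq|J|^2-|J|+1$.

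Assume that $J$ contains three elements $a,b,c$. The set $A=(J+a)\cup(J+b)$ has $\rho(A)\leq 1$ and meets $J+c$ exactly in $\{a+c,b+c\}$. Moreover $|A\cup(J+c)|=3|J|-3<n$. Thus $\rho(\{a+c,b+c\})\leq1$, contradicting minimality.

So we may take $J=\{0,s\}$, and $V$ or $V^\perp$ contains a vector with support $J$. By Lemma \ref{lem:basic}, $\gcd(s,n)=1$ and $U$ or $U^\perp$ is equivalent to $U^{1,n}_{n-s}$. The adjoint of a monomial is a monomial, and the assertion follows.
\end{proof}

From now on we assume \eqref{eq:conn}. In particular, a nonzero vector of $V$ or $V^\perp$ has at least three nonzero components. Writing $\Lambda_J=V\cap\ker\pi_J$, we have $\dim\Lambda_J=n-|J|-\rho(J)$.

\section{The variety of a maximum scattered subspace}

Let $G=\Gr(2,V)$ be the Grassmannian of two-dimensional subspaces of $V$. We consider
\begin{align*}
X&=\{m\in(\PP^1)^n\colon\dim K(m)\geq2\},\\
Y&=\{K\in G\colon\dim\pi_i(K)\leq1\mbox{ for all }i\},\\
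\widetilde X&=\{(K,m)\in G\times(\PP^1)^n\colon\pi_i(K)\subseteq m_i\mbox{ for all }i\},
\end{align*}
with their natural scheme structures. The map $\varphi$ acts on each of them as the Frobenius map of an $\F_q$-structure, and by \eqref{eq:scat} it has no fixed points. The projection $\widetilde X\to X$ is an isomorphism where $\dim K(m)=2$, and $\widetilde X\to Y$ is an isomorphism where all the $\pi_i(K)$ are nonzero. Since $X$ is the locus where $V\to\bigoplus E_i/m_i$ has corank at least two, its components have dimension at least $n-4$. Components are always taken over $\K$.

We need the following facts, from \cite{Ful} and \cite{Fed} respectively.

\begin{result}\label{res:F}
\begin{enumerate}[(i)]
\item The number of rational points of a projective scheme $\cH$ over $\F_q$ is congruent modulo $p$ to the alternating sum of the traces of the $q$-th power map on the spaces $H^j(\cH,\cO_\cH)$.
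\item Let $(\cO,\fm)$ be a regular local ring of characteristic $p$ and let $0\neq g\in\fm$. If $\cO/(g)$ is Frobenius split, then $g^{p-1}$ does not lie in the ideal $\fm^{[p]}$ generated by the $p$-th powers of the elements of $\fm$.
\end{enumerate}
\end{result}

\begin{proposition}\label{prop:pure}
The scheme $Y$ is generically smooth of pure dimension $n-4$. Every component of $X$ has dimension $n-4$, and the locus $\dim K(m)\geq3$ has dimension at most $n-6$.
\end{proposition}
\begin{proof}
The scheme $Y$ is cut out by the $n$ conjugate sections $\omega_i=\det(\pi_i|_K)$ of $\cO_G(1)$. Their product $g$ defines an anticanonical hypersurface $\cH$ of $G$ over $\F_q$ with no rational points. Its dualizing sheaf is trivial, and $H^j(\cH,\cO_\cH)$ is one-dimensional for $j=0,\dim\cH$ and zero otherwise. By Result \ref{res:F}(i), Frobenius is nonzero on the top cohomology, so $\cH$ is Frobenius split by Serre duality.

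Let $(\cO,\fm)$ be the local ring of $G$ along an irreducible subvariety of $Y$, of codimension $h$ in $G$. Since $\fm^{h(p-1)+1}\subseteq\fm^{[p]}$, Result \ref{res:F}(ii) shows that $g$ has order at most $h$. For a component of $Y$ this gives $h=n$. In that case the $\omega_i$ are also independent modulo $\fm^2$. Otherwise they would lie in $I+\fm^2$ for an ideal $I$ with $n-1$ generators, and then $g^{p-1}\in I^{n(p-1)}+\fm^{n(p-1)+1}\subseteq\fm^{[p]}$. This proves the first assertion.

On the part of $Y$ where exactly $l$ of the spaces $\pi_i(K)$ vanish, $g$ has order at least $n+l$. Since $\dim G=2n-4$, this part has dimension at most $n-4-l$, and the fibres of $\widetilde X$ over it have dimension $l$. Hence $\dim\widetilde X\leq n-4$, which gives the other assertions.
\end{proof}

We use affine coordinates $t_j$ on $(\PP^1)^n$, with $m_j=\la(1,t_j)\ra$. Suppose $\dim K(m)=2$. After choosing a generator of $m_j$, the map $\pi_j$ induces linear forms $u_j$ on $K(m)$ and $u'_j$ on $K'(m)$. Put $\xi_j=u_j\otimes u'_j$. The space $K'(m)$ is dual to the cokernel of $V\to\bigoplus E_i/m_i$, so the tangent space of the determinantal scheme $X$ at $m$ is
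\begin{equation}\label{eq:tan}
\Big\{(\tau_j)\in\K^n\colon\sum_j\tau_j\xi_j=0\Big\}.
\end{equation}

Let $T\subset\Z_n$ be a $4$-set. For distinct $i,j\in T$, let $P_{ij}$ be the determinant of
\[V\longrightarrow E_i\oplus E_j\oplus\bigoplus_{l\notin T}E_l/m_l .\]
It is a polynomial over $\F_{q^n}$ of degree at most one in each $t_l$, $l\notin T$. Let $\Omega_T$ be the open subset of $\K^{T^c}$ where no $P_{ij}$ vanishes.

\begin{lemma}\label{lem:four}
The set $\Omega_T$ is nonempty. Over $\Omega_T$ we have $\dim K(m)=2$ on $X$ and, for any $i\in T$, the coordinate $m_i$ identifies $X$ with the scheme of eigenlines of a $2\times2$ matrix $\Xi$ of regular functions. The matrices $\Xi$ and $1-\Xi$ are invertible, and the eigenvalue at $m$ is a cross-ratio of the forms $u_j$, $j\in T$. The two eigenvalues are distinct exactly where a polynomial $\Delta_T$, of degree at most $4$ in each variable, is nonzero.
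\end{lemma}
\begin{proof}
If $P_{ij}$ vanishes at a point, there is a nonzero $v\in V$ with $v_i=v_j=0$ and $v_l\in m_l$ for $l\notin T$. Let $N$ be the set of indices where $v$ vanishes, so $2\leq |N|\leq n-3$. The points arising from a given $N$ form a set of dimension at most $\dim\Lambda_N-1+|N\setminus T|\leq n-5$, by \eqref{eq:conn}. Hence $P_{ij}\neq0$.

Label $T$ as $\{1,2,3,4\}$. Over $\Omega_T$, the space $\{v\in V\colon v_l\in m_l\mbox{ for }l\notin T\}$ is mapped isomorphically onto $E_1\oplus E_2$. On it $\pi_3=A_1\pi_1+A_2\pi_2$ and $\pi_4=B_1\pi_1+B_2\pi_2$ with invertible matrices $A_k,B_k$. The equations of $X$ become $A_1m_1=m_3=A_2m_2$ and $B_1m_1=m_4=B_2m_2$. So we take $\Xi=A_1^{-1}A_2B_2^{-1}B_1$. If $u_3=\alpha_1u_1+\alpha_2u_2$ and $u_4=\beta_1u_1+\beta_2u_2$, the eigenvalue is the cross-ratio $\alpha_2\beta_1/(\alpha_1\beta_2)$. Finally $\det\Xi=a/b$ and $\det(1-\Xi)=c/b$, where $a,b,c$ are $P_{13}P_{24}$, $P_{14}P_{23}$, $P_{12}P_{34}$ up to sign. Thus $\Delta_T=(a+b-c)^2-4ab$.
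\end{proof}

Let $Z$ be a component of $X$. Call a $4$-set $T$ a \emph{basis} of $Z$ if $Z$ dominates $(\PP^1)^{T^c}$. Since $\dim X=n-4$, the matrix $\Xi$ is not scalar, and therefore
\begin{equation}\label{eq:two}
\mbox{every $4$-set is a basis of one or two components of $X$.}
\end{equation}
Moreover the corresponding projections have degree at most two.

The bases of $Z$ define a matroid $M(Z)$ of rank four on $\Z_n$, namely the dual of the algebraic matroid of the coordinates on $Z$. We use the terminology of \cite{Ox}, and \emph{class} means parallel class of non-loops. The projection of $Z$ to $(\PP^1)^{A^c}$ has dimension $n-4-|A|+\rk(A)$. The cocircuits, that is the complements of the hyperplanes, are the minimal sets $D$ such that $Z$ does not dominate $(\PP^1)^D$. When we speak of $K$, $K'$, $u_j$ and $u'_j$ for $Z$, they are taken at a general point of $Z$.

\begin{lemma}\label{lem:mat}
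Let $Z$ be a component of $X$.
\begin{enumerate}[(i)]
\item Let $i$ be a non-loop, let $v\in K$ be nonzero with $v_i=0$, and suppose that $N=\{j\colon v_j=0\}$ has at least two elements. Then $\rk(N)=1$ and $\rho(N)=2$. The cocircuits disjoint from $N$ are the minimal nonempty sets $D\subseteq N^c$ with $\rho(N\cup D)\leq2$. The same holds for $K'$ and $\rho'$.
\item An index $j$ is a loop if and only if $u_j=0$ or $u'_j=0$. Two non-loops $i,j$ are parallel if and only if $u_i,u_j$ are proportional, and if and only if $u'_i,u'_j$ are proportional. Three elements of distinct classes are independent, and so are their tensors $\xi_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The projection of $Z$ to $(\PP^1)^{N^c}$ lies in the closure of the image of $\PP(\Lambda_N)$ under $v\mapsto(\la v_j\ra)_{j\notin N}$. Comparing dimensions gives $\rk(N)+\rho(N)\leq3$. By \eqref{eq:conn} we get $\rk(N)=1$ and $\rho(N)=2$, and the two varieties coincide.

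For $D\subseteq N^c$ we have $\dim\pi_D(\Lambda_N)=|D|+\rho(N\cup D)-2$. So we must show that $\PP(\Lambda_N)$ dominates $(\PP^1)^D$ if and only if $\dim\pi_{D'}(\Lambda_N)>|D'|$ for all nonempty $D'\subseteq D$. Necessity is clear. For sufficiency put $A=\pi_D(\Lambda_N)$ and consider the subvariety of $\PP(A)\times(\PP^1)^D$ defined by $x_j\in m_j$, $j\in D$. It maps onto $(\PP^1)^D$, and its components have dimension at least $\dim\PP(A)$. The part where $x$ vanishes exactly on $D'\neq\emptyset$ has dimension at most $\dim\PP(A)-\dim\pi_{D'}(A)+|D'|<\dim\PP(A)$. Hence the part where all $x_j\neq0$ is dense, as required.

(ii) By \eqref{eq:tan}, a set of indices with linearly independent tensors is independent in $M(Z)$. If $u_j=0$ or $u'_j=0$, then $m_j$ can be varied freely without leaving $X$, so $j$ is a loop. If $i,j$ are non-loops and either pair of forms is proportional, then $i,j$ are parallel by (i). Conversely, if they are parallel then $\xi_i,\xi_j$ are proportional. Finally, three tensors whose first factors and whose second factors are pairwise independent are linearly independent.
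\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We first show that $\varphi^2$ moves every component of $X$. This is the only point where $q\geq17$ is used. We then examine separately the components without loops and those with loops.

\subsection{The components fixed by $\varphi^2$}

We need the adjunction formula in a form that allows singularities and excess components.

\begin{lemma}\label{lem:adj}
Let $W$ be a smooth projective variety, $\cE$ a vector bundle of rank $c=\dim W-2$, and $\cX$ the zero scheme of a section of $\cE$. Let $\cS$ be a two-dimensional component along which $\cX$ is generically smooth, and let $S$ be the minimal resolution of its normalization. Then the pullback of $K_W+\det\cE$ to $S$ is linearly equivalent to $K_S+B$, where $B$ is effective and lies over the singular locus of $\cX$.
\end{lemma}
\begin{proof}
The Koszul complex of the section maps to $\cO_\cS$. Applying $\mathcal{E}xt^c(-,\omega_W)$ and restricting to $\cS$ gives a map from the dualizing sheaf $\omega_\cS$ to $(\omega_W\otimes\det\cE)|_\cS$, which is an isomorphism where $\cX$ is smooth. It defines a divisor $B$ with the required class and support. Composing it with the trace map of the normalization shows that the image of $B$ on the normalization is effective. So $B=B^+-B^-$, where $B^+,B^-$ are effective without common components and $B^-$ is exceptional. Minimality of the resolution gives $B\cdot B^-=-K_S\cdot B^-\leq0$, whence $(B^-)^2\geq0$. The intersection form on exceptional curves is negative definite, so $B^-=0$.
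\end{proof}

\begin{proposition}\label{prop:fixed}
No component $Z$ of $X$ satisfies $\varphi^2Z=Z$.
\end{proposition}
\begin{proof}
Suppose that $\varphi^2Z=Z$. As $n$ is odd, $M(Z)$ is invariant under all translations. So it has no loops, and its classes are the cosets of a proper subgroup $H$. Since $\rho(H)=|H|\neq2$, Lemma \ref{lem:mat} gives $|H|=1$.

Near a general point of $Z$ the schemes $X$ and $Y$ are isomorphic. By Proposition \ref{prop:pure} and \eqref{eq:tan}, the $\xi_j$ span a space of dimension four. If four consecutive tensors were dependent, then any four consecutive ones would be, and all the $\xi_j$ would lie in a space of dimension three, because any three are independent. Hence each set $T$ of four consecutive indices is a basis of $Z$. Moreover the general fibre of $X\to(\PP^1)^{T^c}$ has a reduced point, so $\Delta_T\neq0$.

\medskip
\noindent\emph{Step 1: $\varphi Z=Z$.} Suppose not. For each such $T$, the two components with basis $T$ are $Z$ and $\varphi^nZ=\varphi Z$. So the eigenvalues of $\Xi$ are distinct rational functions $\lambda,\lambda'$, and $\lambda'$ is obtained from $\lambda$ by raising the coefficients to the power $q^n$. Both $\lambda$ and $1-\lambda$ are units on $\Omega_T$, hence products of powers of irreducible factors of the $P_{ij}$. The factors of a given $P_{ij}$ involve disjoint sets of variables, so each is defined over $\F_{q^n}$ up to a scalar. Therefore $\lambda'/\lambda$ and $(1-\lambda')/(1-\lambda)$ are constants. As $\lambda\neq\lambda'$, this forces $\lambda$ to be constant.

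It follows that the $n$ distinct points $\la u_j\ra$ are projectively equivalent to a configuration $z=(z_j)\in(\PP^1)^n$ which does not depend on the general point $m\in Z$. Then $\varphi^2z$ is projectively equivalent to $z$, and by Lang's theorem for $\mathrm{PGL}_2$ we may assume $\varphi^2z=z$. No $z_j$ is $\infty$, since otherwise all would be. Write $zx=(z_jx_j)_j$ and $A=\{x\in V\colon zx\in V\}$. For general $m\in Z$ the space $K(m)$ has a basis $x,zx$, and $x$ determines $m$. So $\dim A\geq n-3$. The space $A\cap\varphi A$ is $\varphi$-stable of dimension at least $n-6>0$, and therefore contains a fixed vector $x\neq0$. For the fixed point $m=(\la x_j\ra)_j$ we have $x,zx\in K(m)$, against \eqref{eq:scat}.

\medskip
\noindent\emph{Step 2: an irreducible plane curve.} Put $d=n-4$ and $T=\{d+1,\dots,n\}$. The image of $Z$ in $(\PP^1)^{[1,d+1]}$ is an irreducible hypersurface $\Phi(t_1,\dots,t_{d+1})=0$. By Lemma \ref{lem:four} it is birational to $Z$, and $\Phi$ has degree at most two in each variable. By Step 1, $\Phi$ has the same degree $e\in\{1,2\}$ in $t_1$ and in $t_{d+1}$, and it is separable in both.

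We claim that $\Phi$ is absolutely irreducible over $\LL=\K(t_2,\dots,t_d)$. Otherwise $e=2$ and $\Phi$ is a product of two conjugate factors of bidegree $(1,1)$ over a separable quadratic extension $\LL'$ of $\LL$. Then $\K(Z)=\LL'(t_1)=\LL'(t_{d+1})$. By purity of the branch locus, and since $(\PP^1)^{[2,d]}$ is simply connected, $\LL'/\LL$ ramifies along a nonempty divisor. Let $I\subseteq[2,d]$ be the set of coordinates on which this divisor depends. The branch divisors of $\K(Z)$ over $(\PP^1)^{[1,d]}$ and over $(\PP^1)^{[2,d+1]}$ both depend exactly on the coordinates in $I$. But $\varphi$ carries the first to the second, so $I+1=I$, which is absurd.

The substitution $t_j=y^{q^{j-1}}$ does not annihilate any nonzero polynomial of degree less than $q$ in each variable. We use this to show that
\[\Phi_y(s,t)=\Phi(s,y^q,\dots,y^{q^{d-1}},t)\]
is absolutely irreducible over $\K(y)$, as a form of bidegree $(e,e)$. Since $q>16$, it suffices to express the irreducibility of $\Phi$ by the non-vanishing of polynomials of degree at most $8$ in its coefficients with respect to $s=t_1$ and $t=t_{d+1}$.

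For $e=1$ the determinant does this. For $e=2$ write $\Phi=at^2+bt+c$ with $a,b,c\in\LL[s]$. After translating $s$ by a constant, $\gamma=(b^2-4ac)(0)$ is nonzero. A nonzero resultant of $a$ and a $\K$-linear combination of $b$ and $c$, as binary quadratic forms, has degree $4$. It ensures that $a\neq0$ and that no factor involves $s$ alone. It remains to exclude a solution $w=at$ of $w^2+bw+ac=0$ which is a polynomial in $s$ of degree at most two. The two power series solutions $\sum w_is^i$ correspond to the choices of $w_0$, and such a solution is a polynomial of degree at most two if and only if $w_3=w_4=0$. Putting $r=2w_0+b(0)$, so that $r^2=\gamma$, we have
\[w_3=g_3/r^5,\qquad w_4=g_4/r^7,\]
where $g_i$ is a universal form of degree $2i$ in the coefficients of $a,b,c$. Over $\mathbb Q$ this follows by expanding $w=(-b+\sqrt{b^2-4ac})/2$. The recursion for the $w_i$ only divides by $r$, and $\gamma$ is a primitive polynomial, so the $g_i$ have integer coefficients and the formulas hold in every characteristic. As $\Phi$ is absolutely irreducible, $g_3$ or $g_4$ is nonzero. Together with $\gamma$ and the resultant, this gives the required polynomials.

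\medskip
\noindent\emph{Step 3: a surface with two disjoint sections.} Let $\theta=1+q+\dots+q^{d-1}$. Let $C$ be the smooth projective model of a component of the curve $\Phi(y,y^q,\dots,y^{q^{d-1}},t)=0$ on which $y$ is nonconstant. On $C$ the function $y$ has some degree $\nu\geq1$, and $t$ has degree at most $2\theta$. For general $y$, the point $(y,y^q,\dots,y^{q^{d-1}})$ lies in $\Omega_T$ and $\Delta_T$ does not vanish at it. By Lemma \ref{lem:four} we obtain a morphism $(K,m)\colon C\to\widetilde X$ with $m(C)\subseteq Z$, given by $t_j=y^{q^{j-1}}$ for $1\leq j\leq d$ and $t_{d+1}=t$. Composing with $\varphi$ gives a second morphism $(\varphi K,\varphi m)$. The key point is that
\[(\varphi m)_j=m_j\qquad\mbox{for }2\leq j\leq d .\]

Let $\cV$ be the kernel of $V\otimes\cO_C\to\bigoplus_{j=2}^dE_j/m_j$. The line bundle $E_j/m_j$ has degree $\nu q^{j-1}$, so $\cV$ is a subbundle of rank five with $\deg\cV\geq-\nu\theta$. Put $R=T\cup\{1\}$ and
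\[W=\Gr(2,\cV)\times\prod_{i\in R}\PP(E_i),\]
a smooth variety of dimension $12$ fibred over $C$. The incidence conditions of $\widetilde X$ with indices in $R$ define the zero scheme $\cX\subset W$ of a section of a bundle $\cE$ of rank $10$. Let $\eta$ be the Pl\"ucker class and $h_i$ the class of a point of $\PP(E_i)$. Then
\[\det\cE=5\eta+2\sum_{i\in R}h_i,\qquad K_W=K_C-2\det\cV-5\eta-2\sum_{i\in R}h_i .\]
So $K_W+\det\cE$ is the pullback of $K_C-2\det\cV$.

The two morphisms give sections $\Sigma,\Sigma'$ of $\cX\to C$. They are disjoint, because $\varphi$ has no fixed point on $Y$. The generic fibre of $\cX$ is a fibre of $\widetilde X\to(\PP^1)^{[2,d]}$. By Lemma \ref{lem:four}, $\widetilde X$ is \'etale over $(\PP^1)^{[1,d]}$ at the point given by $\Sigma$, and over $(\PP^1)^{[2,d+1]}$ at the point given by $\Sigma'$. Hence the generic fibre is a smooth curve at both points, and $Z$ is the only component of $X$ through their images. The geometric components of the generic fibre through these two points therefore both map onto the irreducible curve $\Phi_y=0$. By Lemma \ref{lem:four}, a general point of that curve has only one preimage, so the two components coincide.

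Thus $\Sigma$ and $\Sigma'$ lie on one two-dimensional component $\cS$ of $\cX$, and $\cX$ is smooth at their general points. They lift to disjoint sections, denoted in the same way, of the surface $S\to C$ of Lemma \ref{lem:adj}. Neither is contained in $B$. By adjunction,
\[-\Sigma^2=K_S\cdot\Sigma-\deg K_C\leq-2\deg\cV\leq2\nu\theta,\qquad\mbox{and likewise}\qquad-\Sigma'^2\leq2\nu\theta .\]

\medskip
\noindent\emph{Step 4: the Hodge index inequality.} Let $F$ be a fibre of $S\to C$ and let $h$ be the pullback of $h_{d+1}$. On $\Sigma$ the coordinate $t_{d+1}$ equals $t$, while on $\Sigma'$ it equals $y^{q^d}$. So
\[h^2=0,\qquad h\cdot F=e,\qquad h\cdot\Sigma\leq2\theta,\qquad h\cdot\Sigma'=\nu q^d,\qquad\Sigma\cdot\Sigma'=0 .\]
The class $2\Sigma-\Sigma'-h/e$ is orthogonal to $F$. By the Hodge index theorem \cite[Theorem V.1.9]{Har} its square is not positive, that is,
\[4\Sigma^2+\Sigma'^2-\frac4e\,h\cdot\Sigma+\frac2e\,h\cdot\Sigma'\leq0 .\]
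Therefore $\nu q^d\leq4\theta+5e\nu\theta\leq14\nu\theta$. But $q^d>(q-1)\theta\geq16\theta$, a contradiction.
\end{proof}

We have $M(\varphi Z)=M(Z)+1$. By \eqref{eq:two}, $\varphi^{2n}$ fixes every component. So $Z+a:=\varphi^{(n+1)a}Z$ defines an action of $\Z_n$ on the components, with $M(Z+a)=M(Z)+a$. Since $\gcd(n+1,2n)=2$, Proposition \ref{prop:fixed} shows that every orbit has odd length at least three. In particular, by \eqref{eq:two},
\begin{equation}\label{eq:three}
\mbox{if $a$ generates $\Z_n$, then $Z$, $Z+a$ and $Z+2a$ have no common basis.}
\end{equation}

\begin{lemma}\label{lem:dense}
Let $Z$ be a component of $X$.
\begin{enumerate}[(i)]
\item There are no indices $i\neq j$ such that every $4$-set containing $i$ but not $j$ is a basis of $Z$.
\item $M(Z)$ has a loop or two parallel elements.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The group $\Z_n$ has at least six generators, so one of them, $a$, satisfies $j-i\notin\{\pm a,\pm2a\}$. As $n\geq7$, some $4$-set contains $i,i+a,i+2a$ and avoids $j,j+a,j+2a$. It would contradict \eqref{eq:three}.

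(ii) Otherwise every $3$-set is independent in the matroids $M_k=M(Z+k)$, $k=0,1,2$. Fix two indices $a,b$. For the remaining indices write $c\sim_kd$ if $a,b,c,d$ lie in a hyperplane of $M_k$. Each $\sim_k$ is an equivalence relation with at least two classes, and by \eqref{eq:three} any two indices are related by some $\sim_k$. Two equivalence relations with at least two classes each cannot cover all pairs. So there are $c,d$ related by $\sim_2$ only. Choose $f$ with $f\not\sim_2c$. After possibly interchanging $c$ and $d$, we have $f\sim_0c$ and $f\sim_1d$. Now in each $M_k$ three elements of $\{a,c,d,f\}$ span a hyperplane which misses the fourth. This set is a common basis, against \eqref{eq:three}.
\end{proof}

\subsection{The balanced subsets of $\Z_n$}

Call $A\subseteq\Z_n$ \emph{balanced} if $2\leq|A|\leq n-2$ and $\rho(A)=\rho'(A)=2$. Translates and complements of balanced sets are balanced. Let $A,B$ be balanced. If $|A\cap B|\geq2$ and $|A\cup B|\leq n-2$, then $A\cap B$ and $A\cup B$ are balanced, by submodularity and \eqref{eq:conn}. Applying this to $A$ and $B^c$, we see that $A\setminus B$ is balanced if $|A\setminus B|\geq2$ and $|B\setminus A|\geq2$.

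\begin{lemma}\label{lem:triple}
A balanced $3$-set is a translate of $\{0,s,2s\}$ for some generator $s$ of $\Z_n$. In that case there are $w\in V$ and $y\in V^\perp$, with entries in $\F_{q^n}$ and support $\{0,s,2s\}$, such that $\overline w_0=\overline y_{2s}$.
\end{lemma}
\begin{proof}
A balanced $3$-set $J$ is the support of vectors $w\in V$ and $y\in V^\perp$ with entries in $\F_{q^n}$. Let $j,k\in J$ be distinct, and suppose that $a=j-k$ occurs only once as a difference in $J$. The supports of the orthogonal vectors $w$ and $\varphi^ay$ then meet only in $j$, so $\overline w_j=\overline y_k$. If $J$ is not an arithmetic progression, this applies to all $j\neq k$, since $n$ is odd. Then all the $\overline w_j$ are equal, against Lemma \ref{lem:basic}(ii). So we may take $J=\{0,s,2s\}$. By Lemma \ref{lem:basic}(i) $s$ is a generator, and so $2s$ occurs only once as a difference.
\end{proof}

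\begin{lemma}\label{lem:int}
Let $A$ be balanced with $3\leq|A|\leq n-3$.
\begin{enumerate}[(i)]
\item $A$ contains a balanced $3$-set.
\item If $\{0,s,2s\}$ is balanced, then $A$ is an arithmetic progression with difference $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $J\subseteq A$ be a minimal balanced set with at least three elements, and suppose $|J|\geq4$. By Lemma \ref{lem:basic}(i), $J-J$ generates $\Z_n$. The function $\beta(a)=|J\setminus(J+a)|$ is subadditive, and minimality gives $\beta(a)\leq2$ whenever $\beta(a)<|J|$, that is, for all $a\in J-J$.

If $|J|\geq5$, it follows that $J-J$ is closed under addition, so $J-J=\Z_n$. Then $3(n-3)\leq|J|(n-|J|)=\sum_a\beta(a)\leq2(n-1)$, which is impossible since $n\geq|J|+3\geq8$.

Let $|J|=4$. For $a\neq0$ we have $\beta(a)\neq0$ because $n$ is odd, and $\beta(a)\neq1$ because $J\cap(J+a)$ would be a balanced $3$-set. So each nonzero element of $J-J$ occurs exactly twice as a difference. If $J$ were a translate of $\{0,a,b,a+b\}$, we would get $a+b\in\{\pm(a-b),-(a+b)\}$, impossible for $n$ odd. Hence all repeated differences come from three-term progressions, and we may assume $J\supset\{-a,0,a\}$. As $2a$ is repeated, $J=\{-a,0,a,3a\}$ after possibly changing the sign of $a$. As $3a$ is repeated, $7a=0$. So $n=7$, and the balanced set $J^c=\{2a,4a,5a\}$ contradicts Lemma \ref{lem:triple}.

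(ii) Relabel $\Z_n$ so that $s=1$. Taking unions, all intervals of size between $2$ and $n-2$ are balanced. We first show that a balanced $3$-set is an interval. Otherwise $\{0,r,2r\}$ is balanced for some $2\leq r\leq(n-1)/2$. If $r=(n-1)/2$, then $1=-2r$, and interchanging the roles of the two progressions reduces us to $r=2$. So let $r\leq(n-3)/2$. Then $[0,r]\cup\{2r\}$ is balanced, and so is its intersection $\{r-1,r,2r\}$ with $[r-1,2r]$. This set is not an arithmetic progression, against Lemma \ref{lem:triple}.

Now suppose that $A$ is not an interval. As $n$ is odd, we may assume, passing to the complement if necessary, that $A$ has a run of at least two consecutive elements. While $|A^c|\geq4$, we can extend this run by one element at one of its ends so that $A$ is still not an interval. The new set is balanced, being the union of $A$ with an interval of size three. Eventually $A^c$ is a balanced $3$-set which is not an interval, a contradiction.
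\end{proof}

\subsection{The components without loops}

\begin{proposition}\label{prop:LP}
If some $M(Z)$ has no loops, then $U$ is $\GL(2,q^n)$-equivalent to some $U^{2,n}_{s,\delta}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:dense}(ii) there is a class $N$ with $2\leq|N|\leq n-3$. By Lemma \ref{lem:mat} there are $v\in K$ and $v'\in K'$ vanishing exactly on $N$, and $N$ is balanced. We claim that there is a balanced set $\{0,s,2s\}$ such that two elements of $N$ differ by $s$. For $|N|\geq3$ this follows from Lemmas \ref{lem:triple} and \ref{lem:int}(i).

Let $|N|=2$. If $D$ is a cocircuit disjoint from $N$, then $N\cup D$ is balanced by Lemma \ref{lem:mat}(i). All other cocircuits contain $N$. So a $4$-set with exactly one element in $N$ is a basis, unless it misses a cocircuit $D$ for which $N\cup D$ is balanced of size between $3$ and $n-3$. By Lemma \ref{lem:dense}(i) such a $D$ exists, and hence some $\{0,s,2s\}$ is balanced.

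Suppose that the claim fails. Relabel $\Z_n$ so that $s=1$, and translate $Z$ so that $N=\{0,r\}$ with $2\leq r\leq(n-1)/2$. By Lemma \ref{lem:int}(ii), each such $D$ contains one of the arcs $[1,r-1]$ and $[r+1,n-1]$. Two cases occur.
\begin{itemize}
\item $r\geq3$. Take a $4$-set containing $0,2,r+1$ and avoiding $1,r,r+2$. For $k=0,1,2$ it contains exactly one element of $N+k$ and meets both arcs between the two elements of $N+k$. It is a common basis of $Z$, $Z+1$ and $Z+2$, against \eqref{eq:three}.
\item $r=2$. Here $|N\cup D|\leq n-3$ forces $D$ to contain the first arc $\{1\}$. So $\{0,1,4,5\}$ is a basis of $Z-1$, $Z$, $Z+3$ and $Z+4$. The integers $-1,0,3,4$ take at least three values modulo any odd number greater than one. Hence three of these components are distinct, against \eqref{eq:two}.
\end{itemize}
This proves the claim.

Return to the original labelling and let $w,y$ be as in Lemma \ref{lem:triple}. Since $s$ generates $\Z_n$, we may translate $Z$ so that $0,s\in N$ and $2s\notin N$. The supports of $v$ and $y$ meet only in $2s$, so $\la y_{2s}\ra=\la v_{2s}\ra=m_{2s}$. In the same way $\la w_{2s}\ra=\la v'_{2s}\ra=m_{2s}$. Hence $\overline w_{2s}=\overline y_{2s}=\overline w_0$. By Lemma \ref{lem:basic}(ii), $\overline w_s$ is a different point and, in a suitable basis of $\F_{q^n}^2$, the subspace $U$ contains all the vectors $(x,\delta x^{q^s}+x^{q^{n-s}})$, $x\in\F_{q^n}$, for some $\delta\neq0$. Comparing dimensions completes the proof.
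\end{proof}

\subsection{The components with loops}

\begin{lemma}\label{lem:loop}
If $M(Z)$ has a loop, then it has exactly four classes.
\end{lemma}
\begin{proof}
Suppose that there are at least five. Interchanging $V$ and $V^\perp$ if necessary, we may assume that $L=\{j\colon u_j=0\}$ is nonempty. For a class $Q$, take a nonzero vector of $K$ vanishing on $Q$ and let $N_Q$ be the set of all indices where it vanishes. By Lemma \ref{lem:mat}, $N_Q$ consists of $Q$ and some loops, $\rho(N_Q)=2$, and $N_Q\cap N_{Q'}=L$ for $Q\neq Q'$.

If $|L|\geq2$, submodularity and \eqref{eq:conn} give $\rho(N_Q\cup N_{Q'})\leq2$. Then $N_{Q'}$ contains a cocircuit by Lemma \ref{lem:mat}(i), and this can only be $Q'$. So a basis meets every class, which is impossible. Hence $L=\{l\}$.

Let $Q,Q'$ be distinct classes and let $D$ be a cocircuit disjoint from them. We claim that
\begin{equation}\label{eq:claim}
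\mbox{if }|N_Q\cup N_{Q'}\cup D|\leq n-2,\mbox{ then $D$ is a single class.}
\end{equation}
Indeed, submodularity applied to $N_Q\cup D$ and $N_{Q'}\cup D$ gives $\rho(L\cup D)\leq2$, that is, $\dim\pi_D(\Lambda_L)\leq|D|+1$. If $D$ contains two classes, then $\pi_D$ is injective on $K\subseteq\Lambda_L$, so the map $\pi_D(\Lambda_L)\to\bigoplus_{j\in D}E_j/m_j$ is not onto. Hence there is a nonzero $y\in V^\perp\cap E_{L\cup D}$ with $y_j\in m_j$ for all $j\in D$. Let $D'\neq\emptyset$ be its support in $D$. The points of $(\PP^1)^D$ arising from a given $D'$ form a set of dimension at most
\[\dim(V^\perp\cap E_{L\cup D'})-1+|D\setminus D'|=|D|-\rho(L\cup D')\leq|D|-2 .\]
But $Z$ projects onto a hypersurface of $(\PP^1)^D$, because $D$ is a cocircuit. This proves \eqref{eq:claim}.

Every class lies in a hyperplane which misses two classes. Indeed, extend it to a basis: a fifth class lies in at most one of the three hyperplanes spanned by the given class and two other basis elements. Applying \eqref{eq:claim} to each pair of classes in such a hyperplane, we see that it has exactly three classes, that they are singletons, and that each loop lies in two of the three sets $N_Q$. So all classes are singletons and $l$ is the only loop.

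By \eqref{eq:claim} again, a hyperplane with at least four non-loops misses just one index $i$. If there is such a hyperplane, every $4$-set containing $i$ but not $l$ is a basis. If there is none, every $4$-set avoiding $l$ is a basis. Both conclusions contradict Lemma \ref{lem:dense}(i).
\end{proof}

\begin{proposition}\label{prop:exists}
Some $M(Z)$ has no loops.
\end{proposition}
\begin{proof}
Otherwise every component has exactly four classes. Interchanging $V$ and $V^\perp$ if necessary, take a component $Z$ with a basis $T$ and an index $l$ such that $u_l=0$. Put $R=T\cup\{l\}$ and fix a general point $(m_j)_{j\notin R}$. We work in the projective space $\PP^4$ of
\[V_R=\{v\in V\colon v_j\in m_j\mbox{ for }j\notin R\}.\]
Since the determinants $P_{ij}$ of all $4$-subsets of $R$ are nonzero, the kernels of the $\pi_a$, $a\in R$, are planes $\Gamma_a$. Any two of them meet in a single point $v_{ab}$, which lies on no third one.

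A general point of $Z$ over $(m_j)_{j\notin R}$ gives a line $K_0\subset\Gamma_l$ which meets every $\Gamma_a$, and so contains $v_{al}$ for all $a\in T$. For distinct $a,b\in T$ let $\Pi_{ab}=\la K_0,v_{ab}\ra=\la v_{al},v_{bl},v_{ab}\ra$. This is the only plane meeting each of $\Gamma_a,\Gamma_b,\Gamma_l$ in a line. By Proposition \ref{prop:pure}, $\dim K(m)\leq2$ over our general point, so no plane meets all five $\Gamma_a$ in lines. Thus
\begin{equation}\label{eq:cover}
\mbox{planes $\Pi_{ab}$ whose pairs of indices cover $T$ cannot all coincide.}
\end{equation}

For $i\in T$ choose, by \eqref{eq:two}, a component $Z_i$ with basis $R\setminus\{i\}$, and take $K_i$, $K'_i$ at a general point $m$ of $Z_i$ over $(m_j)_{j\notin R}$. Write $T=\{i,j,a,b\}$ in any way. If a nonzero $y\in K'_i$ has $y_i=y_j=0$, then $y_a,y_b,y_l$ are nonzero, and orthogonality to $y$ makes the conditions $v_a\in m_a$, $v_b\in m_b$, $v_l\in m_l$ dependent on $V_R$. They then define the plane $\Pi_{ab}$, so $K_i\subset\Pi_{ab}$. As $M(Z_i)$ has four classes, one of the following holds for $Z_i$.
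\begin{itemize}
\item $u_i=0$. Then $K_i$ contains every $v_{ia}$, so $\Pi_{ia}=\la K_0,K_i\ra$ for all $a\in T\setminus\{i\}$, against \eqref{eq:cover}.
\item $i$ is parallel to some $j\in T$. Then $v_{ij}\in K_i\subset\Pi_{ab}$, so $\Pi_{ij}=\Pi_{ab}$, against \eqref{eq:cover}.
\item $u'_i=0$. Since $K_i\neq K_0$, we get $\Pi_{ab}=\la K_0,K_i\ra$ for all distinct $a,b\in T\setminus\{i\}$. By \eqref{eq:cover} this happens for at most one $i$.
\item $i$ is parallel to $l$. Then $T$ is a basis of $Z_i$, and $Z_i\neq Z$. Different indices $i$ of this kind give different components, so by \eqref{eq:two} this happens for at most one $i$.
\end{itemize}
Since $|T|=4$, we have a contradiction.
\end{proof}

Propositions \ref{prop:mono}, \ref{prop:LP} and \ref{prop:exists} prove Theorem \ref{thm:sub}. By Result \ref{res:Sh}, Theorem \ref{main} follows.

\section{The maximum scattered $\F_q$-linear sets of $\PG(1,q^n)$}

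An $n$-dimensional $\F_q$-subspace $U$ of $\F_{q^n}^2$ defines the \emph{$\F_q$-linear set}
\[L_U=\{\la u\ra_{\F_{q^n}}\colon u\in U,\ u\neq0\}\subseteq\PG(1,q^n).\]
It has $(q^n-1)/(q-1)$ points exactly when $U$ is maximum scattered, and then $L_U$ is also called \emph{maximum scattered}. The linear sets projectively equivalent to those of $U^{1,n}_s$ and of $U^{2,n}_{s,\delta}$ are said to be of \emph{pseudoregulus type} and of \emph{Lunardon--Polverino type}, respectively. For $n=3$ every maximum scattered linear set is of the first type \cite{LV}, and for $n=5$ it is of one of the two types \cite{LPe}. Together with Theorem \ref{thm:sub} this gives the following.

\begin{theorem}
Let $q\geq17$ and let $n\geq3$ be odd. Every maximum scattered $\F_q$-linear set of $\PG(1,q^n)$ is of pseudoregulus type or of Lunardon--Polverino type.
\end{theorem}

\section*{Final remark}

Since the case $q=2$ is settled by \cite{Pay}, a new scattered polynomial over an extension of odd degree can exist only for $q\in\{3,4,5,7,8,9,11,13,16\}$. We do not decide these nine cases. The hypothesis $q\geq17$ enters only in Steps 2--4 of Proposition \ref{prop:fixed}, so for such a polynomial the variety $X$ would have an absolutely irreducible component defined over $\F_q$ and without rational points. We also make no claim for even $n$. There $\varphi$ may interchange two components of $X$, the cosets of the subgroup of order two can be combined into balanced sets, and the examples of \cite{MMZ,LZ,GGLT} show that the list in Theorem \ref{main} has to be enlarged.

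\begin{thebibliography}{99}

\bibitem{BZZ} D. Bartoli, C. Zanella and F. Zullo, A new family of maximum scattered linear sets in $\PG(1,q^6)$, \emph{Ars Math. Contemp.} 19 (2020).

\bibitem{BZ} D. Bartoli and Y. Zhou, Exceptional scattered polynomials, \emph{J. Algebra} 509 (2018).

\bibitem{BL} A. Blokhuis and M. Lavrauw, Scattered spaces with respect to a spread in $\PG(n,q)$, \emph{Geom. Dedicata} 81 (2000).

\bibitem{CMPZ} B. Csajb\'ok, G. Marino, O. Polverino and C. Zanella, A new family of MRD-codes, \emph{Linear Algebra Appl.} 548 (2018).

\bibitem{CMZ} B. Csajb\'ok, G. Marino and F. Zullo, New maximum scattered linear sets of the projective line, \emph{Finite Fields Appl.} 54 (2018).

\bibitem{CZ} B. Csajb\'ok and C. Zanella, Maximum scattered $\F_q$-linear sets of $\PG(1,q^4)$, \emph{Discrete Math.} 341 (2018).

\bibitem{Del} P. Delsarte, Bilinear forms over a finite field, with applications to coding theory, \emph{J. Combin. Theory Ser. A} 25 (1978).

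\bibitem{Fed} R. Fedder, $F$-purity and rational singularity, \emph{Trans. Amer. Math. Soc.} 278 (1983).

\bibitem{Ful} W. Fulton, A fixed point formula for varieties over finite fields, \emph{Math. Scand.} 42 (1978).

\bibitem{GGLT} A. Giannoni, G. G. Grimaldi, G. Longobardi and M. Timpanella, Generalizing a family of scattered quadrinomials in $\F_{q^{2t}}[X]$, arXiv:2601.09415.

\bibitem{Ham} Y. O. Hamidoune, An isoperimetric method in additive theory, \emph{J. Algebra} 179 (1996).

\bibitem{Har} R. Hartshorne, \emph{Algebraic Geometry}, Springer, 1977.

\bibitem{Knu} A. Knutson, Frobenius splitting, point-counting, and degeneration, arXiv:0911.4941.

\bibitem{LV} M. Lavrauw and G. Van de Voorde, On linear sets on a projective line, \emph{Des. Codes Cryptogr.} 56 (2010).

\bibitem{LLZ} S. Lia, G. Longobardi and C. Zanella, Towards the classification of maximum scattered linear sets of $\PG(1,q^5)$, arXiv:2507.23409.

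\bibitem{LPe} G. Longobardi and V. Pepe, The classification of maximum scattered linear sets of $\PG(1,q^5)$, arXiv:2609.35617.

\bibitem{LZ} G. Longobardi and C. Zanella, Linear sets and MRD-codes arising from a class of scattered linearized polynomials, \emph{J. Algebraic Combin.} 53 (2021).

\bibitem{LP} G. Lunardon and O. Polverino, Blocking sets and derivable partial spreads, \emph{J. Algebraic Combin.} 14 (2001).

\bibitem{LTZ} G. Lunardon, R. Trombetti and Y. Zhou, Generalized twisted Gabidulin codes, \emph{J. Combin. Theory Ser. A} 159 (2018).

\bibitem{Man} Yu. I. Manin, On cubic congruences to a prime modulus, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 20 (1956).

\bibitem{MMZ} G. Marino, M. Montanucci and F. Zullo, MRD-codes arising from the trinomial $x^q+x^{q^3}+cx^{q^5}\in\F_{q^6}[x]$, \emph{Linear Algebra Appl.} 591 (2020).

\bibitem{MT} A. Mattuck and J. Tate, On the inequality of Castelnuovo--Severi, \emph{Abh. Math. Sem. Univ. Hamburg} 22 (1958).

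\bibitem{Ox} J. Oxley, \emph{Matroid Theory}, second edition, Oxford University Press, 2011.

\bibitem{Pay} S. E. Payne, A complete determination of translation ovoids in finite Desarguian planes, \emph{Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur.} 51 (1971).

\bibitem{Sh} J. Sheekey, A new family of linear maximum rank distance codes, \emph{Adv. Math. Commun.} 10 (2016).

\bibitem{Zan} C. Zanella, A condition for scattered linearized polynomials involving Dickson matrices, \emph{J. Geom.} 110 (2019).

\end{thebibliography}

\end{document}
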